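\documentclass[french,english,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\field}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\smashprod}{\mathbin{\#}}

\begin{document}
\selectlanguage{english}

\title[The smash product and permanental varieties]{The smash product and the codimension of permanental varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

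\begin{abstract}
We prove that the $k+1$ maximal permanents of a generic $k\times(k+1)$ matrix form a regular sequence, as conjectured by Boralevi, Carlini, Micha{\l}ek, and Ventura. More generally, for all $n>k$ the maximal permanents of a $k\times n$ matrix define a variety of codimension $n$. The characteristic of the field is $0$ or larger than $k$. The proof reduces the question to diagonal perturbations of matrices of rank one. Their permanents are values of a linear functional which satisfies a differential identity (expressible through the {\em smash} product of Aguiar, Ferrer, and Moreira), and this prevents them from vanishing together. It follows that the singular locus of the $n\times n$ permanent has codimension at least $n+2$, and that the partition rank of the permanent is exactly $n$.
\end{abstract}

\begin{otherlanguage}{french}
\begin{abstract}
Nous montrons que les $k+1$ permanents maximaux d'une matrice g\'en\'erique $k\times(k+1)$ forment une suite r\'eguli\`ere, comme l'ont conjectur\'e Boralevi, Carlini, Micha{\l}ek et Ventura. Plus g\'en\'eralement, pour tout $n>k$, les permanents maximaux d'une matrice $k\times n$ d\'efinissent une vari\'et\'e de codimension $n$. La caract\'eristique du corps est nulle ou sup\'erieure \`a $k$. La preuve ram\`ene la question aux perturbations diagonales des matrices de rang un. Leurs permanents sont des valeurs d'une forme lin\'eaire v\'erifiant une identit\'e diff\'erentielle (exprimable \`a l'aide du produit {\em smash} d'Aguiar, Ferrer et Moreira), ce qui les emp\^eche de s'annuler tous \`a la fois. Il en r\'esulte que le lieu singulier du permanent $n\times n$ est de codimension au moins $n+2$, et que le rang de partition du permanent vaut exactement $n$.
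\end{abstract}
\end{otherlanguage}

\selectlanguage{english}

\section*{Introduction}

The purpose of this paper is to find the dimension of the variety on which all maximal permanents of a rectangular matrix vanish. We approach it through one family of matrices, whose permanents are computed by polynomials in a single variable according to the commutative diagram
\begin{equation}\label{E:diagram}
\begin{gathered}
\xymatrix@R=20pt@C=30pt{
(\field^2)^k\ar[r]\ar[d] & \field^{k\times k}\ar[d]^{\per}\\
\field[t]\ar[r]_{\chi} & \field }
\end{gathered}
\end{equation}
A point $(a_i,z_i)_{1\leq i\leq k}$ is sent along the top to the matrix with entries $a_i+z_i\delta_{iv}$, and down the left side to the polynomial $\prod_i(z_i-a_it)$. The functional $\chi$ takes $t^j$ to $(-1)^jj!$.

Throughout, $\field$ is an algebraically closed field. The codimension of a closed set is the least codimension of one of its irreducible components.

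The permanent of a square matrix $A=(A_{iv})$ of size $k$ is
\[\per(A)=\sum_{\sigma\in S_k}A_{1\sigma(1)}\cdots A_{k\sigma(k)}\,.\]
For $1\leq k<n$, let $P_{k,n}\subseteq\field^{k\times n}$ be the set of matrices all of whose $k\times k$ submatrices have permanent zero. The corresponding variety for determinants has codimension $n-k+1$. Much less is known about permanents, which are not invariant under row operations. Ideals of $2\times2$ permanents were analyzed by Laubenbacher and Swanson~\cite{LS}, and ideals of $3\times 3$ permanents by Kirkup~\cite{Kir}. Boralevi, Carlini, Micha{\l}ek, and Ventura~\cite{BCMV} showed that in characteristic $0$
\begin{equation}\label{E:main}
\codim P_{k,n}=n
\end{equation}
for $k\leq 4$, and they conjectured that $P_{k,k+1}$ is a complete intersection for every $k$.

Their motivation was a problem going back to von zur Gathen~\cite{Gat}, that of finding the codimension of the singular locus of the hypersurface $\per_n=0$ in $\field^{n\times n}$. This number is at most $2n$, with equality for $n\leq4$; see~\cite{ABV}. Von zur Gathen bounded it below by $5$. The bound was raised to $6$ in~\cite{BCMV}, and this is the best general bound known to us.

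We prove~\eqref{E:main} for all $k<n$, provided that $k!\neq0$ in $\field$ (Theorem~\ref{T:main}). This settles the conjecture.

The tool is the identity $\chi(tf+tf'+f)=0$. It can be expressed through the smash product of Aguiar, Ferrer, and Moreira~\cite{AFM}, which interpolates between the external and internal products of symmetric functions. In Section~\ref{S:smash} we consider this product on polynomials in one variable. For instance,
\[t^2\smashprod t^2=t^4+4t^3+2t^2\,,\]
where the first term is the external product, the last is the internal one, and the middle term records partial overlaps. Diagram~\eqref{E:diagram} expresses a permanent as the value of $\chi$ on an external product, for which $\chi$ is not multiplicative. It is multiplicative for the smash product: in the example, $4=24-24+4$. The identity $\chi(tf+tf'+f)=0$ turns finitely many vanishing conditions into infinitely many (Theorem~\ref{T:chi}).

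In Section~\ref{S:family} we deduce that $P_{k,k+1}$, viewed in a product of $k$ projective spaces, is disjoint from a certain product of lines (Theorem~\ref{T:family}). In Section~\ref{S:codim} we show that a component of codimension at most $k$ either meets every product of lines or imposes many conditions on a proper subset of the rows. The second alternative is excluded by induction.

Section~\ref{S:sing} treats permanents of smaller size. There we bound the codimension of the singular locus below by $n+2$ (Corollary~\ref{C:sing}), so that it grows linearly. We do not determine its exact value. We also obtain the partition rank of the permanent and the order of magnitude of its strength.

Several ingredients are borrowed. The use of the functional $t^j\mapsto j!$ to evaluate permanents is classical in rook theory; see for instance Even and Gillis~\cite{EG}. Permanents are studied as products in a squarefree algebra by Yu~\cite{Yu}. Torus actions, and the view that the case $n=k+1$ governs both wider matrices and the singular locus, come from~\cite{BCMV}. Lemma~\ref{L:lines} is a case of the criterion for positivity of multidegrees of Castillo, Cid-Ruiz, Li, Monta\~no, and Zhang~\cite{CCLMZ}; we include a short proof.

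\section{The smash product of polynomials in one variable}\label{S:smash}

Write $t^j$ for the non-commutative symmetric function $X_{(1^j)}$, the sum of all permutations in $S_j$. The external product of $t^p$ and $t^q$ is $t^{p+q}$. By~\cite[Section 3]{AFM}, their smash product is
\begin{equation}\label{E:smash}
t^p\smashprod t^q=\sum_{r=0}^{\min(p,q)}\binom pr\binom qr\,r!\;t^{p+q-r}\,.
\end{equation}
The coefficients are integers, so~\eqref{E:smash} defines an associative product on $\field[t]$ in any characteristic. We continue to denote the ordinary (external) product by juxtaposition. Taking $p=1$ gives
\begin{equation}\label{E:smash-t}
t\smashprod f=tf+tf'\qquad\text{for all $f\in\field[t]$}\,.
\end{equation}

For $\alpha\in\field$, define a linear functional on $\field[t]$ by
\[\chi_\alpha(t^j):=\alpha(\alpha-1)\cdots(\alpha-j+1)\,.\]

\begin{proposition}\label{P:character}
The map $\chi_\alpha:(\field[t],\smashprod)\to\field$ is a morphism of algebras.
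\end{proposition}

\begin{proof}
By~\eqref{E:smash-t},
\[\chi_\alpha(t\smashprod t^j)=\chi_\alpha(t^{j+1})+j\chi_\alpha(t^j)=\alpha\,\chi_\alpha(t^j)\,.\]
Hence $\chi_\alpha(t\smashprod f)=\chi_\alpha(t)\chi_\alpha(f)$ for all $f$. The $j$-th smash power of $t$ is monic of degree $j$, so $t$ generates the algebra, and the result follows.
\end{proof}

The functional in~\eqref{E:diagram} is $\chi:=\chi_{-1}$. We need Proposition~\ref{P:character} in the form
\begin{equation}\label{E:relation}
\chi(t\smashprod f+f)=0\qquad\text{for all $f\in\field[t]$}\,.
\end{equation}
With respect to the external product, $\chi$ is non-degenerate in the following sense.

\begin{lemma}\label{L:nondeg}
Suppose $k!\neq0$ in $\field$. If $w$ is a non-zero polynomial of degree at most $k$, then $\chi(wq)\neq0$ for some polynomial $q$.
\end{lemma}

\begin{proof}
We have
\[\chi(t^it^j)=(-1)^ii!\,\binom{i+j}{i}\,(-1)^jj!
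\text{ \ and \ }
\binom{i+j}{i}=\sum_r\binom ir\binom jr\,.\]
Thus the matrix $\bigl(\chi(t^it^j)\bigr)_{0\leq i,j\leq k}$ equals $LL^{T}$, where $L_{ir}=(-1)^ii!\binom ir$. The matrix $L$ is triangular with non-zero diagonal entries, so $LL^T$ is invertible.
\end{proof}

This lemma and~\eqref{E:relation} enter into the next result, on which the rest of the paper depends.

\begin{theorem}\label{T:chi}
Suppose $k!\neq0$ in $\field$, and let $F$ be a non-zero polynomial of degree at most $k$. Then either $\chi(F)\neq0$, or $F$ has a non-zero root $\xi$ such that
\[\chi\Bigl(\frac{tF}{t-\xi}\Bigr)\neq0\,.\]
\end{theorem}

\begin{proof}
Assume that all these values are zero. Let $\xi_1,\ldots,\xi_d$ be the distinct non-zero roots of $F$, and set
\[\rho:=(t-\xi_1)\cdots(t-\xi_d),\qquad w:=F/\rho,\qquad J:=\{q\in\field[t]\mid\chi(wq)=0\}\,.\]
By assumption, the subspace $J$ contains the $d+1$ polynomials
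\[\rho,\quad\frac{t\rho}{t-\xi_1},\quad\ldots,\quad\frac{t\rho}{t-\xi_d}\,.\]
Each has degree $d$. Each is non-zero at exactly one of the points $0,\xi_1,\ldots,\xi_d$, a different point in each case. They are therefore linearly independent, and $J$ contains every polynomial of degree at most $d$.

Let $m_\xi$ be the multiplicity of a root $\xi$ of $F$. The function
\[\sigma:=\frac{t\rho F'}{F}=\sum_{\xi}m_\xi\,\frac{t\rho}{t-\xi}\,,\]
where the sum is over the distinct roots of $F$, including $0$ if it is one, is a polynomial of degree at most $d$. By~\eqref{E:smash-t}, for every $j\geq0$,
\[t\smashprod(t^jF)+t^jF=(t+j+1)\,t^jF+t^{j+1}F'=w\cdot t^j\bigl((t+j+1)\rho+\sigma\bigr)\,.\]
According to~\eqref{E:relation}, $J$ contains $t^j\bigl((t+j+1)\rho+\sigma\bigr)$. This polynomial is monic of degree $d+1+j$.

It follows that $J=\field[t]$. Since $w$ is non-zero and has degree at most $k$, this contradicts Lemma~\ref{L:nondeg}.
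\end{proof}

\section{The permanents of perturbed matrices of rank one}\label{S:family}

Consider the graded algebra
\[B_n:=\field[x_1,\ldots,x_n]/(x_1^2,\ldots,x_n^2)\,.\]
It has a basis consisting of the monomials $x^U=\prod_{v\in U}x_v$, for $U\subseteq[n]$. We identify the $i$-th row of a matrix $A$ with $n$ columns with the linear form $\ell_i=\sum_vA_{iv}x_v$. If $R$ is a set of rows and $|U|=|R|$, the coefficient of $x^U$ in $\prod_{i\in R}\ell_i$ is the permanent of the submatrix with rows $R$ and columns $U$. In particular,
\begin{equation}\label{E:P-product}
P_{k,n}=\{(\ell_1,\ldots,\ell_k)\mid\ell_1\cdots\ell_k=0\text{ in }B_n\}\,.
\end{equation}

For the rest of this section, $n=k+1$. Let $e:=x_1+\cdots+x_n$. Given $(a_i,z_i)\in\field^2$ for $1\leq i\leq k$, set
\begin{equation}\label{E:rows}
\ell_i:=a_ie+z_ix_i \text{ \ and \ } f_i:=z_i-a_it\,.
\end{equation}
We illustrate the matrix with these rows as follows.
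\[\begin{pmatrix}
a_1+z_1&a_1&\cdots&a_1&a_1\\
a_2&a_2+z_2&\cdots&a_2&a_2\\
\vdots&\vdots&\ddots&\vdots&\vdots\\
a_k&a_k&\cdots&a_k+z_k&a_k
\end{pmatrix}\]
Let $\pi_v$ be the permanent obtained by deleting column $v$.

\begin{proposition}\label{P:permanents}
We have
\[\pi_{k+1}=\chi(f_1\cdots f_k)
\text{ \ and \ }
\pi_v=\chi\Bigl(-a_vt\prod_{i\neq v}f_i\Bigr)\text{ for $1\leq v\leq k$}\,.\]
\end{proposition}

\begin{proof}
Expanding the product of the rows,
\[\ell_1\cdots\ell_k=\sum_{I\subseteq[k]}\Bigl(\prod_{i\in I}a_i\Bigr)\Bigl(\prod_{i\in[k]\setminus I}z_i\Bigr)\,e^{|I|}\,x^{[k]\setminus I}\,.\]
The coefficient of $x^{[n]\setminus\{v\}}$ in $e^{|I|}x^{[k]\setminus I}$ is $0$ if $v\in[k]\setminus I$, and otherwise it is $|I|!=\chi\bigl((-t)^{|I|}\bigr)$. For $v=k+1$ all subsets $I$ contribute, which gives the first formula. For $v\leq k$ the subsets that contribute are those containing $v$, which gives the second.
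\end{proof}

The first formula is the commutativity of~\eqref{E:diagram}.

\begin{theorem}\label{T:family}
Suppose $k!\neq0$ in $\field$. If none of the rows in~\eqref{E:rows} is zero, then $\ell_1\cdots\ell_k\neq0$ in $B_{k+1}$.
\end{theorem}

\begin{proof}
The polynomial $F:=f_1\cdots f_k$ is non-zero, of degree at most $k$, and $\chi(F)=\pi_{k+1}$. If $\xi$ is a root of $F$, then $f_v=-a_v(t-\xi)$ for some $v$. For this $v$,
\[\chi\Bigl(\frac{tF}{t-\xi}\Bigr)=\chi\Bigl(-a_vt\prod_{i\neq v}f_i\Bigr)=\pi_v\,.\]
By Theorem~\ref{T:chi}, some $\pi_v$ with $1\leq v\leq k+1$ is non-zero.
\end{proof}

It is instructive to compare with determinants. The determinant of the first $k$ columns of the same matrix is $\chi_1\bigl(\prod_i(z_i+a_it)\bigr)$. Thus determinant and permanent correspond to two characters of the smash product, namely $\chi_1$ and $\chi_{-1}$. The former vanishes on all multiples of $t^2$, so Lemma~\ref{L:nondeg} fails for it. That lemma is the only step of our argument which distinguishes the two.

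\section{The codimension of the variety of maximal permanents}\label{S:codim}

We need two geometric lemmas, valid in any characteristic. Given a non-zero homogeneous element $u\in B_n$, let
\[P_k(u):=\{(\ell_1,\ldots,\ell_k)\mid u\,\ell_1\cdots\ell_k=0\}\subseteq\field^{k\times n}\,.\]

\begin{lemma}\label{L:degenerate}
If $u$ has degree $r$ and $1\leq k<n-r$, then
\[\codim P_k(u)\geq\codim P_{k,n-r}\,.\]
\end{lemma}

\begin{proof}
For $s\in\field^\times$, let $\varphi_s$ be the automorphism of $B_n$ sending $x_v$ to $s^{2^v}x_v$. It multiplies $x^U$ by $s^{\omega(U)}$, where $\omega(U)=\sum_{v\in U}2^v$, and these exponents are distinct. Among the monomials occurring in $u$, let $x^U$ be the one for which $\omega(U)$ is least. Then
\[u_s:=s^{-\omega(U)}\varphi_s(u)\]
is a polynomial in $s$, and $u_0$ is a non-zero multiple of $x^U$.

The sets $P_k(u_s)$ are the fibers of a closed subset of $\AA^1\times\field^{k\times n}$ over $\AA^1$. For $s\neq0$, the map $\varphi_s$ identifies $P_k(u)$ with $P_k(u_s)$. Every fiber is a cone, so its dimension equals its local dimension at the origin. Upper semicontinuity of local fiber dimension along $\AA^1\times\{0\}$ gives
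\[\dim P_k(u)\leq\dim P_k(x^U)\,.\]
Finally, a matrix belongs to $P_k(x^U)$ if and only if the submatrix formed by the $n-r$ columns outside $U$ belongs to $P_{k,n-r}$.
\end{proof}

For $R\subseteq[k]$, let $\pr_R$ denote the projection of a product of $k$ factors onto the factors indexed by $R$.

\begin{lemma}\label{L:lines}
Let $N\geq2$ and let $Y\subseteq(\PP^N)^k$ be closed and irreducible. Suppose that $\pr_R(Y)$ has codimension at most $|R|$ in $(\PP^N)^R$, for every $R\subseteq[k]$. Then $Y$ meets every product $L_1\times\cdots\times L_k$ of lines $L_i\subseteq\PP^N$.
\end{lemma}

\begin{proof}
We use Rado's theorem~\cite{Rad}: a finite family of subsets of a matroid has an independent system of distinct representatives if and only if, for all $j$, the union of any $j$ members of the family has rank at least $j$.

Choose an affine chart in each factor so that $Y^\circ:=Y\cap(\AA^N)^k$ is non-empty. Let $E_i$ be the set of $N$ coordinates on the $i$-th chart. Algebraic independence of functions on $Y^\circ$ defines a matroid on the disjoint union of the $E_i$, and the rank of $\bigcup_{i\in R}E_i$ is
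\[\dim\pr_R(Y)\geq(N-1)|R|\,.\]
Apply Rado's theorem to the family in which each $E_i$ is repeated $N-1$ times. We obtain $N-1$ coordinates from each $E_i$ which together are algebraically independent on $Y^\circ$. They define a dominant map $Y^\circ\to\AA^{k(N-1)}$. Its general fiber is non-empty, has dimension
\[\delta:=\dim Y-k(N-1)\,,\]
and is the intersection of $Y^\circ$ with a product of lines.

Let $\calG$ be the variety of all $k$-tuples of lines in $\PP^N$. It is irreducible of dimension $2k(N-1)$. The incidence variety
\[\calI:=\{(y,L_1,\ldots,L_k)\in Y\times\calG\mid y\in L_1\times\cdots\times L_k\}\]
is a bundle over $Y$ with fiber $(\PP^{N-1})^k$. It is therefore projective and irreducible, of dimension $\dim Y+k(N-1)$. We have just found a fiber of $\calI\to\calG$ with a component of dimension $\delta$. Hence the image of this map has dimension at least $\dim\calI-\delta=2k(N-1)$. Being closed, the image is all of $\calG$.
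\end{proof}

We can now prove~\eqref{E:main}.

\begin{theorem}\label{T:main}
Let $1\leq k<n$ and suppose $k!\neq0$ in $\field$. Then
\[\codim P_{k,n}=n\,.\]
\end{theorem}

\begin{proof}
The matrices whose first row is zero belong to $P_{k,n}$, so the codimension is at most $n$. We prove the opposite inequality by induction on $k$ and, for fixed $k$, on $n$. Since $P_{1,n}=\{0\}$, we may assume $k\geq2$. Suppose that $Z$ is an irreducible component of $P_{k,n}$ with
\[\codim Z\leq n-1\,.\]

\smallskip
{\em The case $n=k+1$.} For a set of rows $R\subseteq[k]$, let $Z_R$ be the closure of $\pr_R(Z)$, and let $d(R)$ be its codimension in $\field^{R\times n}$. We claim that
\begin{equation}\label{E:claim}
d(R)<|R|\qquad\text{whenever $\emptyset\neq R\subsetneq[k]$}\,.
\end{equation}

Let $r=|R|$ and $u=\prod_{i\in R}\ell_i$. If $u$ vanished identically on $Z$, then $Z_R$ would lie in $P_{r,n}$. The induction hypothesis would give $\codim Z\geq d(R)\geq n$, contrary to our assumption. So $u\neq0$ at a general point of $Z_R$. By~\eqref{E:P-product}, the fiber of $Z$ over such a point is contained in $P_{k-r}(u)$. By Lemma~\ref{L:degenerate} and the induction hypothesis,
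\[\codim P_{k-r}(u)\geq\codim P_{k-r,n-r}=n-r\,.\]
The dimension of $Z$ is the dimension of $Z_R$ plus that of a general fiber. Therefore
\[n-1\geq\codim Z\geq d(R)+n-r\,,\]
which proves~\eqref{E:claim}.

In particular $d(\{i\})=0$ for each $i$, so no row vanishes identically on $Z$. The torus $(\field^\times)^k$ acts on $P_{k,n}$ by rescaling the rows. As it is connected, it preserves $Z$, and hence each $Z_R$. Let $Y\subseteq(\PP^{n-1})^k$ be the closure of the image of the set of matrices in $Z$ with no zero row. Then $Y$ is irreducible, and $\pr_R(Y)$ has codimension $d(R)$ for every $R$. Moreover, the multihomogeneous equation $\ell_1\cdots\ell_k=0$ holds on all of $Y$.

We have $d(R)\leq|R|$ for every $R$. For proper subsets this follows from~\eqref{E:claim}, and $d([k])=\codim Z\leq n-1=k$. Let $L_i$ be the line spanned by $e$ and $x_i$. By Lemma~\ref{L:lines}, $Y$ meets $L_1\times\cdots\times L_k$. This contradicts Theorem~\ref{T:family}.

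\smallskip
{\em The case $n\geq k+2$.} Let $Z'\subseteq\field^{k\times(n-1)}$ be the closure of the image of $Z$ under deletion of the last column. It is contained in $P_{k,n-1}$, so $\codim Z'\geq n-1$ by induction. Since $Z\subseteq Z'\times\field^k$ and the latter is irreducible, we must have
\[Z=Z'\times\field^k\text{ \ and \ }\codim Z'=n-1\,.\]
Thus the last column of a matrix in $Z$ is arbitrary. Expanding the maximal permanents that involve this column, we see that all permanents of size $k-1$ vanish on $Z'$.

Now delete any one row. The image of $Z'$ lies in $P_{k-1,n-1}$, which has codimension $n-1$ by induction. The same comparison of dimensions shows that $Z'$ is stable under arbitrary changes of the deleted row. This holds for every row, so $Z'=\field^{k\times(n-1)}$. This contradicts $\codim Z'=n-1$.
\end{proof}

In a polynomial ring, $k+1$ homogeneous polynomials of positive degree that generate an ideal of height $k+1$ form a regular sequence. Heights do not change when the field is extended. We thus obtain the conjecture of~\cite{BCMV}.

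\begin{corollary}\label{C:regular}
Over any field of characteristic $0$ or larger than $k$, the $k+1$ maximal permanents of a generic $k\times(k+1)$ matrix form a regular sequence.
\end{corollary}

Some restriction on the field is necessary. In characteristic $2$ permanents are determinants, and $P_{k,k+1}$ has codimension $2$. Our argument says nothing about odd characteristics that do not exceed $k$.

\section{The singular locus of the permanent}\label{S:sing}

Theorem~\ref{T:main} also gives information on permanents which are not maximal.

\begin{theorem}\label{T:rank}
Let $1\leq k\leq m$ and $k<n$, and suppose $k!\neq0$ in $\field$. The variety of $m\times n$ matrices all of whose $k\times k$ permanents vanish has codimension at least
\[n+(m-k)(n-k+1)\,.\]
\end{theorem}

\begin{proof}
Let $Z$ be an irreducible component. Let $r\geq0$ be the largest size of a permanent that does not vanish identically on $Z$, the empty permanent being $1$. By Laplace expansion, $r\leq k-1$. After permuting the rows, we may assume that $u:=\ell_1\cdots\ell_r$ is non-zero at a general point of $Z$. By the choice of $r$, we have $u\ell_j=0$ on $Z$ for every $j>r$.

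The projection of $Z$ to the first $r+1$ rows lies in $P_{r+1,n}$, so it has codimension at least $n$ by Theorem~\ref{T:main}. Over a general point of this projection, each of the other $m-r-1$ rows is confined to $P_1(u)$. By Lemma~\ref{L:degenerate}, this subspace has codimension at least $n-r$. Hence
\[\codim Z\geq n+(m-r-1)(n-r)\geq n+(m-k)(n-k+1)\,.\qedhere\]
\end{proof}

The bound exceeds by $k-1$ the codimension $(m-k+1)(n-k+1)$ of the corresponding determinantal variety.

Let $\Sing(\per_n)\subseteq\field^{n\times n}$ be the singular locus of the hypersurface $\per_n=0$. The partial derivatives of $\per_n$ are the permanents of size $n-1$, and their vanishing forces that of $\per_n$. So $\Sing(\per_n)$ is the variety of Theorem~\ref{T:rank} for $m=n$ and $k=n-1$. It contains all matrices with two zero rows.

\begin{corollary}\label{C:sing}
Let $n\geq2$ and suppose $(n-1)!\neq0$ in $\field$. Then
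\[n+2\leq\codim\Sing(\per_n)\leq2n\,.\]
\end{corollary}

For the determinant this codimension is $4$ for all $n\geq2$. We do not know whether the upper bound $2n$ is always attained for the permanent.

We turn to expansions of the form
\begin{equation}\label{E:expansion}
\per_n=g_1h_1+\cdots+g_sh_s\,,
\end{equation}
where all factors are homogeneous of positive degree. The least possible $s$ is the {\em strength} of $\per_n$. The {\em partition rank} is the least $s$ under the further requirement that each $g_a$ be multilinear in some set of rows and $h_a$ multilinear in the remaining rows. Laplace expansion along a row shows that both numbers are at most $n$.

\begin{corollary}\label{C:partition}
Let $n\geq2$ and suppose $(n-1)!\neq0$ in $\field$. The partition rank of $\per_n$ is $n$, and its strength is at least $n/2+1$.
\end{corollary}

\begin{proof}
In any expansion~\eqref{E:expansion}, the common zeros of the $2s$ factors form a non-empty subset of $\Sing(\per_n)$ of codimension at most $2s$. By Corollary~\ref{C:sing}, $2s\geq n+2$.

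If the factors are multilinear in complementary sets of rows, label them so that the last row always occurs in $h_a$. The common zeros of $g_1,\ldots,g_s$ form a non-empty subset of $\field^{(n-1)\times n}$ of codimension at most $s$. At such a point the permanent vanishes for every choice of the last row, so the point belongs to $P_{n-1,n}$. By Theorem~\ref{T:main}, $s\geq n$.
\end{proof}

The second half of this proof is the standard comparison between partition rank and the geometric rank of Kopparty, Moshkovitz, and Zuiddam~\cite{KMZ}. In their language, Theorem~\ref{T:main} says that the permanent, as a multilinear form in its $n$ rows, has geometric rank $n$, the largest possible value. The determinant has geometric rank $2$.

\begin{thebibliography}{99}

\bibitem{AFM}
M. Aguiar, W. Ferrer, and W. Moreira, \emph{The smash product of symmetric functions. Extended abstract}, arXiv preprint, December 2004.

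\bibitem{ABV}
J. Alper, T. Bogart, and M. Velasco, \emph{A lower bound for the determinantal complexity of a hypersurface}, Found. Comput. Math. \textbf{17} (2017), 829--836.

\bibitem{BCMV}
A. Boralevi, E. Carlini, M. Micha{\l}ek, and E. Ventura, \emph{On the codimension of permanental varieties}, Adv. Math. \textbf{461} (2025).

\bibitem{CCLMZ}
F. Castillo, Y. Cid-Ruiz, B. Li, J. Monta\~no, and N. Zhang, \emph{When are multidegrees positive?}, Adv. Math. \textbf{374} (2020).

\bibitem{EG}
S. Even and J. Gillis, \emph{Derangements and Laguerre polynomials}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 135--143.

\bibitem{Gat}
J. von zur Gathen, \emph{Permanent and determinant}, Linear Algebra Appl. \textbf{96} (1987), 87--100.

\bibitem{Kir}
G. A. Kirkup, \emph{Minimal primes over permanental ideals}, Trans. Amer. Math. Soc. \textbf{360} (2008), 3751--3770.

\bibitem{KMZ}
S. Kopparty, G. Moshkovitz, and J. Zuiddam, \emph{Geometric rank of tensors and subrank of matrix multiplication}, Discrete Anal. (2023).

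\bibitem{LS}
R. C. Laubenbacher and I. Swanson, \emph{Permanental ideals}, J. Symbolic Comput. \textbf{30} (2000), 195--205.

\bibitem{Rad}
R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford Ser. \textbf{13} (1942), 83--89.

\bibitem{Yu}
Y. Yu, \emph{The permanent rank of a matrix}, J. Combin. Theory Ser. A \textbf{85} (1999), 237--242.

\end{thebibliography}

\end{document}
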